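# Sharp memory–sample trade-offs in high dimensions via an angle-based reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A streaming learner sees each observation once and carries only a bounded summary of the past. We study how many observations it needs to estimate a $p$-dimensional regression direction to accuracy $\varepsilon$ from Gaussian covariates, using $S$ bits of memory. We treat the memory as a pre-trained model, as in transfer learning, and bound its value by that of a direction at a known angle from the truth. For linear regression with noise level $\sigma\le1$ and $S\gtrsim p\log(p/\varepsilon)$, we show that the sample complexity has order $p\{1+\log(1/\varepsilon)/(1+S/p^2)+\sigma^2/\varepsilon^2\}$. For $S=o(p^2)$ we also find the leading constant. Without noise, $(2+o(1))\,p\log(1/\varepsilon)$ observations are necessary and sufficient, uniformly in $\varepsilon$, so the Kaczmarz iteration is asymptotically optimal. At fixed accuracy we obtain the exact limit for every single-index model. In particular, the factor of two between online and batch learning of halfspaces cannot be removed with subquadratic memory.

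## 1 Introduction

Data often cannot be kept after they are used. Sensors produce more measurements than they can store, and retention rules may require individual records to be deleted. What survives is a fitted model, which is updated as new observations arrive. This raises the question of how much statistical efficiency is lost when that model has limited size.

Memory constraints can be costly. Raz (2016, 2017) showed that learning parities requires either quadratic memory or exponentially many samples. Over the reals, lower bounds are known for sparse regression (Steinhardt and Duchi, 2015), for fitting a given dataset in one pass (Dagan et al., 2019), and for planted structures (Dudeja and Hsu, 2024; Garg et al., 2026).

The basic continuous example is linear regression,
$$y_i=x_i^\top\beta+\sigma e_i,\qquad x_i\sim N(0,I_p),\quad e_i\sim N(0,1),\quad \|\beta\|=1. \tag{1}$$
When $\sigma=0$, Gaussian elimination uses $p$ observations and stores about $p^2$ numbers. The Kaczmarz iteration, a form of stochastic gradient descent, stores $p$ numbers and uses about $2p\log(1/\varepsilon)$ observations (Strohmer and Vershynin, 2009). Sharan et al. (2019) asked what trade-off between these resources is possible. They proved a lower bound of order $p\log\log(1/\varepsilon)$ for learners with at most $p^2/4$ bits.

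The strongest bounds we know are recent. For $\sigma=0$ and each fixed $A$, OpenAI (2026a) shows that $Ap^2$ bits force $\Omega_A(p\log(1/\varepsilon))$ observations. For $o(p^2)$ bits, OpenAI (2026b) gives the explicit bound $2^{-16}p\log_2(1/\varepsilon)$. These statements leave three questions open.

1. What is the trade-off between $p^2$ bits and the $p^2\log(1/\varepsilon)$ bits that elimination uses?
2. Is stochastic gradient descent optimal under subquadratic memory, or only within a large constant of optimal?
3. What happens with noisy or nonlinear outcomes?

The third question has a long history in statistical physics. Kinouchi and Caticha (1992) optimized over a family of single-vector update rules for halfspaces, and the best rule needs twice as many examples as the batch Bayes rule. Opper (1996) and Manoel et al. (2017) studied related online procedures. These analyses concern particular families of algorithms, and do not exclude a better use of the same memory.

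We borrow from transfer learning the setting in which only a fitted model is passed on. Gu, Han and Duan (2022) observed that a pre-trained vector $w$ is informative through its angle with the target, which confines the target to a cone. They use it through the penalty $\lambda\|b\|^2-2\eta w^\top b$. Under optimal tuning, the whole effect of an exactly observed source is to multiply the target's signal strength by the squared sine of that angle.

In this paper, we prove a lower bound of a similar form and answer the three questions. The memory state is a source model for the rest of the stream. We show that, however it is encoded, a subquadratic state does essentially no more than multiply the remaining signal by a squared sine. Iterating this reduction gives the order of the sample complexity across memory sizes (Theorem 1), the exact constant for noiseless regression (Theorem 2), and the exact learning curve for general outcomes (Theorems 3 and 4).

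## 2 Angle-based reduction of a memory state

For a unit vector $z$ and a subspace $V$, write $\sin\Theta(z,V)=\operatorname{dist}(z,V)$. A vector in the second argument stands for its span. Logarithms are natural unless a base is shown.

**Assumption 1 (Gaussian Single-Index Model).** The vector $\beta$ is uniform on the unit sphere $\mathbb S^{p-1}$. Given $\beta$, the pairs $(x_i,y_i)$ are independent, with $x_i\sim N(0,I_p)$ and $y_i\sim P(\cdot\mid x_i^\top\beta)$. The *link* $P$ is a known Markov kernel.

**Assumption 2 (Bounded Memory).** The learner has states $M_i\in\{1,\dots,2^S\}$, with $M_0=1$ and $M_i=F_i(M_{i-1},x_i,y_i)$. Its estimate $\hat\beta$ is a function of $M_n$. All maps are arbitrary Borel maps and may depend on an independent random seed, which is not charged to memory.

Assumption 2 places no limit on computation. We call the event $\sin\Theta(\beta,\hat\beta)\le\varepsilon$ a *success*. Let $n^*(p,S,\varepsilon)$ be the least $n$ for which some learner succeeds with probability at least $2/3$. Since the seed can supply a random rotation, this is also the minimax sample complexity. Each of the $2^S$ possible outputs is successful on a fraction at most $\varepsilon^{p-1}$ of the sphere, so
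$$\Pr(\text{success})\le 2^S\varepsilon^{p-1}. \tag{2}$$

For a unit vector $w\in\mathbb R^d$ and $0<\rho\le1$, the *ring* of radius $\rho$ around $w$ is
$$\{\theta\in\mathbb S^{d-1}:w^\top\theta=\sqrt{1-\rho^2}\}.$$
It is the uncertainty that remains when a source direction and its angle are known. The next result says that a bound valid for every such source extends to every memory state.

**Proposition 1.** *Let $m\ge1$, $k\ge2$ and $\kappa=d-m-k-1\ge0$. Let $\theta$ be uniform on $\mathbb S^{d-1}$, let $X$ be an independent $m\times d$ standard Gaussian matrix, and let $Y$ be generated from $X\theta$ by a Markov kernel. Put $\tau=\sin\Theta(\theta,\operatorname{row}X)$.*

*Let $\psi>0$ be nonincreasing on $(0,1]$, with $\rho^\kappa\psi(\rho)$ nondecreasing. Suppose that each of the Borel functions $s_1,\dots,s_{2^S}:\mathbb S^{d-1}\to[0,1]$ has mean at most $\psi(\rho)$ on every ring of radius $\rho$, for all $\rho$. Then every index $M=M(X,Y)$ satisfies*
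$$\mathbb E\,s_M(\theta)\le L_d\,\sup_W\mathbb E\big[\tau^{-k}\psi(\sin\Theta(\theta,W))\big],\qquad L_d=2^{S/k}\,4d^2\,(25d/k)^{k/2}.$$
*The supremum is over subspaces $W=W(X,Y)\subseteq\operatorname{row}X$ of dimension less than $k$.*

The proof is in Appendix 1. In our application, $(X,Y)$ is one block of the stream and $s_l$ is the probability of eventual success from state $l$. If $S=o(d^2)$, then $k=o(d)$ can be chosen with $L_d=e^{o(d)}$.

Two features allow the bound to be iterated along a long stream. It is homogeneous in $\psi$, so it applies to arbitrarily small probabilities. Also, passing to a ring removes only one dimension, although $W$ may have many.

High moments over memory states were used by Raz (2017) and Sharan et al. (2019), and residual subspheres appear in OpenAI (2026b). The new step is the comparison with a single angle, which loses only a subexponential factor.

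## 3 Sample complexity of linear regression

**Theorem 1.** *There is an absolute constant $C$ with the following property. In model (1), let $p\ge C$, $0\le\sigma\le1$, $0<\varepsilon\le1/2$ and $S\ge Cp\log(p/\varepsilon)$. Then, up to absolute constant factors,*
$$n^*(p,S,\varepsilon)\asymp p\left\{1+\frac{\log(1/\varepsilon)}{1+S/p^2}+\frac{\sigma^2}{\varepsilon^2}\right\}.$$
*The lower bound holds for every $S$.*

The proof is in Appendix 2. The first and last terms are the classical ones, and the middle term is the price of limited memory. By (2), about $p\log_2(1/\varepsilon)$ bits are needed just to hold the answer, so the condition on $S$ is mild.

Consider $\sigma=0$. Below $p^2$ bits, extra memory does not change the order of $n^*$. Between $p^2$ and $p^2\log(1/\varepsilon)$ bits, samples and memory are exchanged according to
$$n^*S\asymp p^3\log(1/\varepsilon).$$
In particular, as $\varepsilon\to0$, a learner that uses $O(p)$ observations needs $\Omega(p^2\log(1/\varepsilon))$ bits. This is the cost of a constant fraction of a full-precision matrix.

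**Theorem 2.** *In model (1) with $\sigma=0$, let $p\to\infty$, and let $\varepsilon\le1/2$ and $S$ vary with $p$ in any way such that $Cp\log(p/\varepsilon)\le S=o(p^2)$. Then*
$$n^*(p,S,\varepsilon)=(2+o(1))\,p\log(1/\varepsilon),$$
*and the Kaczmarz iteration attains this value.*

The proof is in Appendix 4. Momentum, averaging, replay buffers and low-rank preconditioners therefore cannot save any fixed fraction of the observations, as long as they fit in $o(p^2)$ bits.

## 4 Extension to general outcome models

Let $\omega,u$ be independent standard normal variables. For $0<r\le1$, put $z=\sqrt{1-r^2}\,\omega+ru$ and draw $y\sim P(\cdot\mid z)$. Here $\omega$ is the score given by a source whose angle with $\beta$ has sine $r$, and $u$ is the part that the source misses. Define
$$g_r(\omega,y)=\mathbb E[u\mid\omega,y],\qquad J(r)=\mathbb E\,g_r^2\in[0,1],\qquad T_\delta(\varepsilon)=\int_\varepsilon^1\frac{2\,dr}{r\{J(r)+\delta\}}.$$

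**Theorem 3.** *For every $\delta\in(0,1)$ there is $c>0$, depending only on $\delta$, such that the following holds for every link and every $\varepsilon\in(0,1)$. If*
$$p\ge1/c,\qquad S\le cp^2,\qquad n\le p\{T_\delta(\varepsilon)-\delta\},$$
*then every learner succeeds with probability at most $e^{-cp}$.*

The proof is in Appendix 3. The bound is matched by updating a single direction from one batch to the next.

> **Algorithm 1: Sequential direction updates.**
> Fix $\gamma\in(0,1)$. Set $m=\lceil\gamma p\rceil$ and $r_0=1$, and let $w_0$ be any unit vector. While $r_t\ge\varepsilon$:
>
> 1. Truncate $g_{r_t}$ to a bounded function $g$ for which $J_t=(\mathbb E\,gu)^2/\mathbb E\,g^2\ge(1-\gamma)J(r_t)$.
> 2. From the next $m$ observations, accumulate $v=m^{-1}\sum_i g(x_i^\top w_t,y_i)(I-w_tw_t^\top)x_i$.
> 3. Set $r_{t+1}^2=r_t^2/(1+\gamma J_t)$. Let $w_{t+1}$ be the unit vector along $\sqrt{1-r_t^2}\,w_t+\sqrt{r_t^2-r_{t+1}^2}\,v/\|v\|$.
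>
> Return the last $w_t$.

For a suitable $\eta$, the new direction is that of the minimizer of $-2v^\top b+\lambda\|b\|^2-2\eta w_t^\top b$. This is the angle-based penalty added to a linearized loss. The choice of $g$ is the modulation function of Kinouchi and Caticha (1992). Our contribution is its optimality among all learners with subquadratic memory.

**Theorem 4.** *Fix a link and $\varepsilon\in(0,1)$. If $p\to\infty$ and $Cp\log p\le S=o(p^2)$, then*
$$n^*(p,S,\varepsilon)/p\to T_0(\varepsilon)\in(0,\infty].$$
*The limit is finite exactly when $J(1)>0$. In that case Algorithm 1 attains it as $\gamma\to0$.*

The proof is in Appendix 4. We consider three special cases.

*Noisy linear regression.* Here $J(r)=r^2/(r^2+\sigma^2)$, so
$$T_0(\varepsilon)=2\log(1/\varepsilon)+\sigma^2(\varepsilon^{-2}-1).$$

*Halfspaces.* Let $y=\operatorname{sign}(z)$, and let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Then $J(r)=\mathbb E[\varphi(h)^2/\{\Phi(h)\Phi(-h)\}]$ with $h=\omega\sqrt{1-r^2}/r$. As $r\to0$,
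$$\frac{J(r)}r\to\frac1{\sqrt{2\pi}}\int\frac{\varphi(h)^2}{\Phi(h)\Phi(-h)}\,dh\approx0.721 .$$
In terms of the misclassification rate $\mathcal E=\arcsin(\varepsilon)/\pi$, this gives $T_0\approx0.883/\mathcal E$ for small $\mathcal E$. The batch Bayes value is $0.442/\mathcal E$ (Opper and Haussler, 1991; Barbier et al., 2019). The factor of two is thus unavoidable with $o(p^2)$ bits.

*Phase retrieval.* For $y=|z|$ we have $J(1)=0$. No learner with $o(p^2)$ bits attains a fixed nontrivial accuracy from $O(p)$ observations, although this is possible with unlimited memory (Barbier et al., 2019).

## 5 Discussion

We used the angle between a source and a target to bound the value of an arbitrary stored model. This determines the memory–sample trade-off of Gaussian linear regression up to constants. Below quadratic memory it gives exact constants, and shows that storing a single direction is asymptotically optimal.

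Some questions remain. We do not determine the leading constant when $S$ has order $p^2$ or more. When $J(r)\to0$ as $r\to0$, as for halfspaces, our exact constant is for $p\to\infty$ at fixed accuracy. The upper bounds use $p\log(p/\varepsilon)$ bits, slightly more than (2) requires. Finally, the argument relies on rotational invariance and on a single pass over the data.

## Appendix 1. Proof of Proposition 1

For a fixed $m$-dimensional subspace $V$, the variable $\sin^2\Theta(\theta,V)$ has law $\mathrm{Beta}((d-m)/2,m/2)$. When $m=1$, its density relative to $\mathrm{Beta}((d-1)/2,1)$ is increasing, so
$$\Pr\{\sin\Theta(\theta,w)\le x\}\le x^{d-1}. \tag{3}$$
Also, $\log\mathbb E\tau^{-q}$ is the mixed second difference of $\log\Gamma$ at $(d-m-q)/2$, with steps $m/2$ and $q/2$. Since $(\log\Gamma)''(x)\le1/(x-1)$,
$$\mathbb E\,\tau^{-q}\le e^{mq/d}\qquad\text{if }q\ge0\text{ and }m+q+2\le d/2. \tag{4}$$
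Below, $dz$ is the uniform probability measure on $\mathbb S^{d-1}$, and $s$ is any of the functions $s_l$.

**Step 1: from rings to subspaces.** For $\rho\le r$ we have $\psi(\rho)\le\psi(r)(r/\rho)^\kappa$. Decomposing a double cone into rings and using (3),
$$\int_{\sin\Theta(z,w)\le r}s\,dz\le\psi(r)\int_0^r(r/\rho)^\kappa(d-1)\rho^{d-2}\,d\rho\le d\,r^{d-1}\psi(r).$$

Let $\dim V=k-1$ and $h=\sqrt{k/d}$. The unit sphere of $V$ has an $hr$-net with at most $(3/(hr))^{k-1}$ points. If $\sin\Theta(z,V)\le r$, then some net point $w$ has $\sin\Theta(z,w)\le\min(1,r\sqrt{1+h^2})$. Since $(1+h^2)^{d/2}\le e^{k/2}$ and $9e<25$,
$$\int_{\sin\Theta(z,V)\le r}s\,dz\le D\,r^{d-k}\psi(r),\qquad D=d\,(25d/k)^{k/2}. \tag{5}$$
By enlarging $V$, this holds whenever $\dim V<k$.

**Step 2: a weighted bound.** For $a\in(0,1]$, put
$$H_a(r)=\min(1,r/a)^\kappa\,r^{-(d-k-1)}.$$
The assumptions on $\psi$ give $\min(1,r/a)^\kappa\psi(r)\le\psi(a)$ for all $r$. Apply (5) on each shell $e^{-(i+1)/d}<\sin\Theta(z,V)\le e^{-i/d}$. This yields
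$$\int s(z)H_a(\sin\Theta(z,V))\,dz\le eD\,\psi(a)\sum_{i\ge0}e^{-i/d}\le4dD\,\psi(a). \tag{6}$$

**Step 3: removing the choice of state.** Let $\Pi$ be the conditional law of $\theta$ given $(X,Y)$, and let $O$ be an independent Haar orthogonal matrix. The triple $(O\theta,XO^\top,Y)$ has the same law as $(\theta,X,Y)$. Bounding a maximum by an $\ell_k$ norm and using Jensen's inequality,
$$\mathbb E\,s_M(\theta)\le\mathbb E\max_l\int s_l(O\zeta)\,\Pi(d\zeta)\le\mathbb E\Big\{\sum_l\mathbb E\Big[\prod_{j=1}^ks_l(O\zeta_j)\Bigm|X,Y\Big]\Big\}^{1/k}, \tag{7}$$
where $\zeta_1,\dots,\zeta_k$ are independent draws from $\Pi$.

**Step 4: the joint density of the draws.** Fix $(X,Y)$. Because $Y$ depends on $\theta$ only through $X\theta$, we can write
$$\zeta_j=\xi_j+\tau_jv_j,\qquad \xi_j\in\operatorname{row}X,\qquad\tau_j=\sqrt{1-\|\xi_j\|^2}.$$
Given the $\xi_j$, the $v_j$ are independent and uniform on the unit sphere of $\ker X$. Condition on $\xi_1,\dots,\xi_k$.

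For $k$ independent uniform unit vectors in $\mathbb R^N$, $N\ge k$, the off-diagonal entries of the Gram matrix have density $c_N(\det G)^{(N-k-1)/2}$ on the positive definite correlation matrices (Muirhead, 1982, Section 5.1). Since $\det G\le1$, the constant $c_N$ is nondecreasing in $N$.

Let $G$ and $G'$ be the Gram matrices of the $\zeta_j$ and the $v_j$. Then $G_{ij}=\xi_i^\top\xi_j+\tau_i\tau_jG'_{ij}$, and this affine map has Jacobian $\prod_j\tau_j^{k-1}$. An orthogonally invariant law on $k$-tuples is determined by the law of the Gram matrix. Hence $(z_j)=(O\zeta_j)$ has a density with respect to $dz_1\cdots dz_k$, which on its support is at most
$$\Big(\prod_j\tau_j^{-k}\Big)\frac{(\det G')^{\kappa/2}}{(\det G)^{(d-k-1)/2}}. \tag{8}$$

Put $W_j=\operatorname{span}(\xi_i:i<j)$, and define
$$r_j=\operatorname{dist}(z_j,\operatorname{span}(z_i:i<j)),\quad r_j'=\operatorname{dist}(v_j,\operatorname{span}(v_i:i<j)),\quad a_j=\sin\Theta(\zeta_j,W_j).$$
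Then $\det G=\prod r_j^2$ and $\det G'=\prod r_j'^2$. Moreover, $a_j^2=\operatorname{dist}(\xi_j,W_j)^2+\tau_j^2$ depends only on the $\xi_i$.

The span of $\zeta_1,\dots,\zeta_{j-1}$ lies in $W_j\oplus\operatorname{span}(v_i:i<j)$. Therefore
$$r_j^2\ge\operatorname{dist}(\xi_j,W_j)^2+\tau_j^2r_j'^2\ge a_j^2r_j'^2 .$$
Thus $r_j'\le\min(1,r_j/a_j)$, and (8) is at most $\prod_j\tau_j^{-k}H_{a_j}(r_j)$.

**Step 5: integration.** Integrating out $z_k,\dots,z_1$ in this order with (6) gives
$$\mathbb E\Big[\prod_js(O\zeta_j)\Bigm|X,Y,\xi_1,\dots,\xi_k\Big]\le(4dD)^k\prod_j\tau_j^{-k}\psi(a_j).$$
Now integrate out $\xi_k,\dots,\xi_1$. Since $W_j$ depends only on earlier draws, the result is at most $(4dDQ)^k$, where
$$Q=\sup_{W\subseteq\operatorname{row}X,\ \dim W<k}\mathbb E\big[\tau^{-k}\psi(\sin\Theta(\theta,W))\mid X,Y\big].$$
By (7), $\mathbb E\,s_M(\theta)\le L_d\,\mathbb EQ$.

The two monotonicity conditions make $\psi$ continuous. By Fatou's lemma, the supremum defining $Q$ may therefore be restricted to the countably many spaces $X^\top W'$ with $W'$ spanned by rational vectors. A measurable near-maximizer then exists, which completes the proof. ∎

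## Appendix 2. Iteration and proof of Theorem 1

A *$(d,r)$-sphere* is a set $\{\mu+r\theta:\theta\in E,\ \|\theta\|=1\}$, where $E\subseteq\mathbb R^p$ is a $d$-dimensional subspace, $\mu\perp E$ and $\|\mu\|^2=1-r^2$. Restricting $\theta$ to a ring of radius $\rho$ gives a $(d-1,r\rho)$-sphere.

If $\beta$ is uniform on a $(d,r)$-sphere and $b$ is fixed, projection onto $E$ gives $\sin\Theta(\beta,b)\ge r\sin\Theta(\theta,P_Eb)$. So by (3),
$$\Pr\{\sin\Theta(\beta,b)\le\varepsilon\}\le\min(1,\varepsilon/r)^{d-1}. \tag{9}$$

For such a $\beta$ and a block of $m$ observations, let $X$ have rows $P_Ex_i$, and put $Y_i=(P_{E^\perp}x_i,y_i)$. This *block experiment* has the form required by Proposition 1. With $u=X\theta$, the pairs $(u_i,Y_i)$ are i.i.d., and $\mathbb E(\mathbb E[u_i\mid Y_i])^2=J(r)$.

**Lemma 1.** *Let $B=\lceil n/m\rceil$ and $p-B\ge m+k+q+1$. Let $\Psi$ be nonincreasing, with $r^q\Psi(r)$ nondecreasing and $\Psi(r)\ge\min(1,\varepsilon/r)^q$. Suppose that in every block experiment with $d>p-B$, and for every $W$ as in Proposition 1,*
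$$L_d\,\mathbb E\big[\tau^{-k}\Psi(r\sin\Theta(\theta,W))\big]\le R\,\Psi(r).$$
*Then $\Pr(\text{success})\le R^B\Psi(1)$.*

*Proof.* Fix the seed, and pad the stream to $Bm$ observations with ones the learner ignores. Let $s_{t,l}(\beta)$ be the probability of success when the learner is started in state $l$ after $t$ blocks. We claim that $s_{t,l}$ has mean at most $R^{B-t}\Psi(r)$ on every $(p-t,r)$-sphere.

For $t=B$ this follows from (9). For $t<B$ we have $s_{t,l}(\beta)=\mathbb E[s_{t+1,M}(\beta)\mid\beta]$, where $M$ is the state reached from $l$ after the next block. Proposition 1 with $\psi(\rho)=R^{B-t-1}\Psi(r\rho)$ gives the induction step. The case $t=0$, $r=1$ is the lemma. ∎

**Lower bound in Theorem 1.** Suppose a learner succeeds with probability at least $2/3$. Write $A=S/p^2$ and $\ell=\log(1/\varepsilon)$. We treat the three terms in turn.

First, $n\ge p/2$. Otherwise, given all $x_i$ and $x_i^\top\beta$, the vector $\beta$ is uniform on a $(p-n,r)$-sphere, with $r^2\ge1/3$ with probability tending to one. By (9), the success probability would tend to zero.

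Second, take $m=k=q=\lfloor p/16\rfloor$ and $\Psi(r)=(\varepsilon/r)^q$. Suppose $B\le p/2$. Since $\sin\Theta(\theta,W)\ge\tau$, (4) shows that Lemma 1 applies with $R=e^{C_0p(1+A)}$ for an absolute constant $C_0$. Thus
$$2/3\le\exp\{C_0p(1+A)B-q\ell\},$$
and $B\gtrsim\ell/(1+A)$. The same conclusion holds if $B>p/2$, because (2) gives $\ell\le2p(1+A)$. Since $n\ge m$, we get $n\ge mB/2\gtrsim p\ell/(1+A)$.

Third, let $\sigma>0$. The prior is a mixture of uniform laws on $(p-1,2\varepsilon)$-spheres, so the learner succeeds with probability at least $2/3$ on one of them. If the outcomes are instead generated from its centre $\mu$, then (9) bounds the success probability by $2^{-(p-2)}$. The Kullback–Leibler divergence between the two experiments is $2n\varepsilon^2/\sigma^2$. By data processing,
$$2n\varepsilon^2/\sigma^2\ge\{\tfrac23(p-2)-1\}\log2 .$$

**Upper bound in Theorem 1.** We first address rounding. Apart from the matrix $\tilde X$ below, our algorithms use $O(p)$ real registers and a number of observations polynomial in $p/\varepsilon$. With probability $1-o(1)$, the registers stay polynomially bounded. So $O(\log(p/\varepsilon))$ bits per register make the total rounding error in any batch at most $\varepsilon/p$.

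*Gradient batches.* From $N$ fresh observations, form $b'=b+N^{-1}\sum_ix_i(y_i-x_i^\top b)$. Then
$$\mathbb E\|b'-\beta\|^2=\{(p+1)\,\mathbb E\|b-\beta\|^2+p\sigma^2\}/N .$$
With $N=\lceil32p(1+\sigma^2/r^2)\rceil$, a root mean squared error of at most $r$ becomes at most $r/2$, including rounding, as long as $r\ge\varepsilon/3$. Starting from error $r_0\ge\varepsilon$, we reach $\varepsilon/3$ with
$$O\big(p\{1+\log(r_0/\varepsilon)+\sigma^2/\varepsilon^2\}\big) \tag{10}$$
observations. Since $\sin\Theta(\beta,b)\le\|b-\beta\|$, Markov's inequality gives success with probability at least $8/9$. Taking $b=0$ and $r_0=1$ proves the theorem when $A$ is below any fixed constant.

*Iterative refinement.* For large $A$ we first use this classical method (Wilkinson, 1963). Let $j=\lfloor c_0A\rfloor$ for a small absolute constant $c_0$. For a batch of $4p$ observations with design matrix $X$, store the residuals $y-Xb$ and the matrix $\tilde X$ obtained by rounding entries to the nearest multiple of $2^{-j}$. An entry $x$ takes $O(j+|x|)$ bits.

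The entries of $\tilde X-X$ are independent, centred and bounded by $2^{-j}$. By standard random matrix bounds (Vershynin, 2018), the following hold with probability $1-e^{-\Omega(p)}$:

- $\tilde X$ fits in $S/2$ bits;
- $\|\tilde X-X\|=O(2^{-j}\sqrt p)$ and $s_{\min}(\tilde X)\ge\sqrt p/4$;
- the noise vector satisfies $\|e\|\le3\sqrt p$.

The update $b'=b+\tilde X^+(y-Xb)$ has $\beta-b'=\tilde X^+\{(\tilde X-X)(\beta-b)-\sigma e\}$. Including rounding,
$$\|\beta-b'\|\le2^{-j/2}\|\beta-b\|+12\sigma+\varepsilon .$$
After $O(1+\ell/A)$ batches, the error is $O(\sigma+\varepsilon)$. Since $S\ge p\ell$, there are $O(p)$ batches, so the total failure probability is $o(1)$. Gradient batches finish the task, and (10) is then $O(p\{1+\sigma^2/\varepsilon^2\})$. ∎

## Appendix 3. Proof of Theorem 3

We first bound the angle that a short block can reveal.

**Lemma 2.** *For each $\nu\in(0,1)$ there are $c_1,\gamma_1\in(0,1)$, depending only on $\nu$, with the following property. If $1/\gamma_1\le m\le\gamma_1d$ and $k\le c_1m$, then in every block experiment and for every $W$ as in Proposition 1,*
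$$\Pr\{\sin^2\Theta(\theta,W)<1-(J(r)+\nu)m/d\}\le e^{-c_1m}.$$

*Proof.* Write $J=J(r)$, $u=X\theta$ and $W=X^\top W'$ with $\dim W'<k$. Then
$$\|P_W\theta\|^2=\sup_{v\in W'\setminus\{0\}}\frac{(v^\top u)^2}{\|X^\top v\|^2}\le\frac{\|P_{W'}u\|^2}{\lambda_{\min}(XX^\top)}. \tag{11}$$

Let $\nu_0=\nu/20$, and choose $K\ge1$ with $\mathbb E[u_1^2;|u_1|>K]\le\nu_0^2$. Put
$$u_i'=u_i1\{|u_i|\le K\},\qquad g_i'=\mathbb E[u_i'\mid Y_i],\qquad h=\nu_0^2/(48K^2).$$
By the triangle inequality in $L^2$, $(\mathbb E g_i'^2)^{1/2}\le\sqrt J+\nu_0$. Let $\mathcal A$ be the event that
$$\|u\|^2\le2m,\quad\|u-u'\|\le2\nu_0\sqrt m,\quad\|g'\|\le(\sqrt J+2\nu_0)\sqrt m,\quad\|XX^\top/d-I\|\le h .$$
Bernstein's inequality handles the first three conditions. For the last, the singular values of $X$ lie within $\sqrt d\pm2\sqrt m$ with probability at least $1-2e^{-m/2}$. So for small $\gamma_1$ we have $\Pr(\mathcal A^c)\le5e^{-c'm}$, with $c'>0$ depending only on $\nu$.

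Let $\mathcal B=\{\|P_{W'}(u'-g')\|>\nu_0\sqrt m\}$. Let $\Pr_0$ be the law under which $X$ and $(u,Y)$ keep their marginals but are independent. Under $\Pr_0$ and given $(X,Y)$, the coordinates of $u'-g'$ are independent and centred, with ranges of length at most $2K$. Hoeffding's inequality and a $1/2$-net of the unit sphere of $W'$ give
$$\Pr\nolimits_0(\mathcal B)\le5^ke^{-\nu_0^2m/(8K^2)}=5^ke^{-6hm}.$$

Under the true law, $u$ given $X$ has density
$$\frac{\Gamma(d/2)}{\pi^{m/2}\Gamma((d-m)/2)}\det(XX^\top)^{-1/2}\{1-u^\top(XX^\top)^{-1}u\}_+^{(d-m-2)/2}.$$
The first factor is at most $(d/2\pi)^{m/2}$, and $m+2\le hd$ for small $\gamma_1$. On $\mathcal A$, this density is therefore at most $e^{hm+h\|u\|^2}\le e^{3hm}$ times the standard normal density. Hence $\Pr(\mathcal A\cap\mathcal B)\le5^ke^{-3hm}$.

On $\mathcal A\setminus\mathcal B$ we have $\|P_{W'}u\|\le(\sqrt J+5\nu_0)\sqrt m$. So (11) is at most
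$$\frac{(\sqrt J+5\nu_0)^2m}{(1-h)d}\le\frac{(J+\nu)m}d .$$
Taking $c_1$, and then $\gamma_1$, small enough finishes the proof. ∎

**Lemma 3.** *The function $J(r)/r^2$ is nonincreasing. Moreover, $J$ is continuous on $(0,1]$ and $J(r)\le J(1)+3(1-r^2)/r^2$.*

*Proof.* Let $Z$ be a standard Brownian motion, draw $y$ from $z=Z_1$, and let $\mathcal F_t$ be generated by $y$ and $(Z_s)_{s\le t}$. For $t=1-r^2$, the Markov property gives $J(r)/r^2=\mathbb EG_t^2$, where
$$G_t=\mathbb E[(Z_1-Z_t)/(1-t)\mid\mathcal F_t].$$
For $t<t'<1$, the Brownian bridge formula gives
$$\mathbb E[(Z_1-Z_{t'})/(1-t')\mid\mathcal F_t,Z_1]=(Z_1-Z_t)/(1-t).$$
So $G_t$ is a martingale, which proves the first claim.

Next, $r^2\{1-J(r)\}=\mathbb E\operatorname{Var}(z\mid\omega,y)$, and $\omega$ is a Gaussian observation of $z$ with signal-to-noise ratio $(1-r^2)/r^2$. This mean squared error is continuous in the signal-to-noise ratio, with derivative $-\mathbb E[\operatorname{Var}(z\mid\omega,y)^2]$ (Guo et al., 2011, applied conditionally on $y$). The derivative lies in $[-3,0]$ because $\mathbb Ez^4=3$. The other two claims follow. ∎

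**Proof of Theorem 3.** Put $\nu=\delta/10$, and take $c_1,\gamma_1$ from Lemma 2. Set
$$\gamma=\min(\gamma_1/2,\nu/4),\quad m=\lfloor\gamma p\rfloor,\quad\alpha=c_1\delta/64,\quad q=2\alpha p/\delta=c_1p/32 .$$
Choose $k=\lceil\gamma'p\rceil$ with $\gamma'$ small, and then $c$ small, both depending only on $\delta$. We can arrange that, for $p\ge1/c$, $S\le cp^2$ and $d\le p$,
$$k\le c_1m,\qquad2e^kL_d\le e^{\nu\alpha m}. \tag{12}$$

If $\log(1/\varepsilon)>\nu\delta\gamma p/4$, the theorem follows from (2) for small $c$. Otherwise, $T_\delta(\varepsilon)\le2\log(1/\varepsilon)/\delta$ gives $B=\lceil n/m\rceil\le\nu p$. Every dimension arising in Lemma 1 then satisfies $d\ge(1-\nu)p$.

Define
$$\Psi(r)=e^{-\alpha pU(r)},\qquad U(r)=\int_\varepsilon^{\max(r,\varepsilon)}\frac{2\,dx}{x\{J(x)+\delta\}}.$$
The logarithmic slope of $\Psi$ lies in $[-q,0]$, so $\Psi$ satisfies the shape conditions of Lemma 1.

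Fix $r$, and put $\rho_0^2=1-(J(r)+\nu)m/d\ge1-\nu$. By Lemma 3, $J(x)\ge J(r)-\nu$ on $[r\rho_0,r]$. Since $J\le1$ and $\nu<1/10$,
$$U(r)-U(r\rho_0)\le\frac{-\log\rho_0^2}{J(r)+9\nu}\le\frac{1+\nu}{(1-\nu)^2(1+9\nu)}\cdot\frac mp\le(1-\nu)\frac mp .$$

Write $\rho=\sin\Theta(\theta,W)$. On $\{\rho\ge\rho_0\}$ we use the last display. On its complement we use $\Psi(r\rho)\le\tau^{-q}\Psi(r)$, the Cauchy–Schwarz inequality and Lemma 2. Together with (4), this gives
$$\frac{\mathbb E[\tau^{-k}\Psi(r\rho)]}{\Psi(r)}\le e^{(1-\nu)\alpha m+k}+e^{m(k+q)/d-c_1m/2}\le2e^{(1-\nu)\alpha m+k},$$
where the last step uses $(k+q)/d\le c_1/2$.

By (12), Lemma 1 applies with $R=e^{\alpha m}$. Therefore
$$\Pr(\text{success})\le\exp[\alpha\{n+m-pT_\delta(\varepsilon)\}]\le e^{-\alpha\delta p/2},$$
which is at most $e^{-cp}$ for small $c$. ∎

## Appendix 4. Proofs of Theorems 2 and 4

**Proof of Theorem 2.** Here $J\equiv1$. For each $\delta$ and all large $p$, Theorem 3 gives $n^*\ge p\{2\ell/(1+\delta)-\delta\}$, where $\ell=\log(1/\varepsilon)\ge\log2$. This proves the lower bound.

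The Kaczmarz iteration is $b_0=0$ and $b_i=b_{i-1}+(y_i-x_i^\top b_{i-1})x_i/\|x_i\|^2$. It satisfies
$$\|b_n-\beta\|^2=\prod_{i\le n}(1-V_i)\le\exp\Big(-\sum_{i\le n}V_i\Big).$$
The $V_i$ are independent $\mathrm{Beta}(1/2,(p-1)/2)$ variables, with mean $1/p$ and variance at most $2/p^2$. For $n=\lceil2(1+\delta)p\ell\rceil$, Chebyshev's inequality gives $\|b_n-\beta\|\le\varepsilon^{1+\delta/2}$ with probability tending to one.

The updates are nonexpansive, so rounding errors add. With $O(p\log(p/\varepsilon))$ bits, their sum is at most $\varepsilon/p$. The total error is then below $\varepsilon$ for large $p$. ∎

**Proof of Theorem 4.** Theorem 3 and monotone convergence give $\liminf n^*/p\ge T_0(\varepsilon)$. If $J(1)=0$, the last bound in Lemma 3 shows that $T_0(\varepsilon)=\infty$, and we are done. Otherwise $J$ is continuous and $J(r)\ge r^2J(1)>0$, so $T_0(\varepsilon)$ is finite.

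Fix $\gamma$ in Algorithm 1. The sequence $r_t$ is deterministic, and the number of batches does not depend on $p$. We show by induction that $w_t^\top\beta\to\sqrt{1-r_t^2}$ in probability. This holds at $t=0$ because $\beta$ is uniform.

Let $\theta$ be the unit vector along the part of $\beta$ orthogonal to $w_t$, and write $g_i=g(x_i^\top w_t,y_i)$. Given $(w_t,\beta)$, the vector $v$ has the law of
$$\Big(\frac1m\sum_ig_i\,x_i^\top\theta\Big)\theta+\frac1m\Big(\sum_ig_i^2\Big)^{1/2}\xi,$$
where $\xi$ is an independent standard Gaussian vector orthogonal to $w_t$ and $\theta$.

By the induction hypothesis, the conditional law of $(x_i^\top w_t,x_i^\top\beta,y_i)$ converges in total variation to that of $(\omega,z,y)$ at $r=r_t$. Since $g$ is bounded, the coefficient of $\theta$ tends to $\mathbb E\,gu>0$. The squared norm of the second term tends to $\mathbb Eg^2/\gamma$. Hence
$$\frac{\beta^\top v}{\|v\|}\to r_t\sqrt{\frac{\gamma J_t}{1+\gamma J_t}}=\sqrt{r_t^2-r_{t+1}^2}.$$
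As $v\perp w_t$, Step 3 gives $w_{t+1}^\top\beta\to\sqrt{1-r_{t+1}^2}$. Rounding to $O(\log p)$ bits per coordinate changes $v$ and $w_{t+1}$ by $o(1)$, and does not affect the induction.

Finally, $(1-\gamma)J(r_t)\le J_t\le J(r_t)$. Uniform continuity of $J$ on $[\varepsilon/2,1]$ gives, uniformly over the batches,
$$\int_{r_{t+1}}^{r_t}\frac{2\,dr}{rJ(r)}=\gamma\{1+o(1)\}\qquad\text{as }\gamma\to0 .$$
So $\gamma$ times the number of batches tends to $T_0(\varepsilon)$. The last $r_t$ is below $\varepsilon$, so for each fixed $\gamma$ the algorithm succeeds with probability tending to one. ∎

## References

Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborová, L. (2019) Optimal errors and phase transitions in high-dimensional generalized linear models. *PNAS*, 116.

Dagan, Y., Kur, G. and Shamir, O. (2019) Space lower bounds for linear prediction in the streaming model. arXiv:1902.03498.

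Dudeja, R. and Hsu, D. (2024) Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. *Annals of Statistics*, 52.

Garg, S., Hastings, J., Pabbaraju, C. and Sharan, V. (2026) A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770.

Gu, T., Han, Y. and Duan, R. (2022) Robust angle-based transfer learning in high dimensions. arXiv:2210.12759.

Guo, D., Wu, Y., Shamai, S. and Verdú, S. (2011) Estimation in Gaussian noise: properties of the minimum mean-square error. *IEEE Transactions on Information Theory*, 57.

Kinouchi, O. and Caticha, N. (1992) Optimal generalization in perceptrons. *Journal of Physics A*, 25.

Manoel, A., Krzakala, F., Tramel, E. W. and Zdeborová, L. (2017) Streaming Bayesian inference: theoretical limits and mini-batch approximate message-passing. *Allerton Conference*.

Muirhead, R. J. (1982) *Aspects of Multivariate Statistical Theory*. Wiley.

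OpenAI (2026a) Memory and precision in noiseless Gaussian regression. Preprint, github.com/openai/math.

OpenAI (2026b) Subsphere methods for memory-sample lower bounds in noiseless Gaussian regression. Preprint, github.com/openai/math.

Opper, M. (1996) On-line versus off-line learning from random examples: general results. *Physical Review Letters*, 77.

Opper, M. and Haussler, D. (1991) Generalization performance of Bayes optimal classification algorithm for learning a perceptron. *Physical Review Letters*, 66.

Raz, R. (2016) Fast learning requires good memory: a time-space lower bound for parity learning. *FOCS*.

Raz, R. (2017) A time-space lower bound for a large class of learning problems. *FOCS*.

Sharan, V., Sidford, A. and Valiant, G. (2019) Memory-sample tradeoffs for linear regression with small error. *STOC*.

Steinhardt, J. and Duchi, J. (2015) Minimax rates for memory-bounded sparse linear regression. *COLT*.

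Strohmer, T. and Vershynin, R. (2009) A randomized Kaczmarz algorithm with exponential convergence. *Journal of Fourier Analysis and Applications*, 15.

Vershynin, R. (2018) *High-Dimensional Probability*. Cambridge University Press.

Wilkinson, J. H. (1963) *Rounding Errors in Algebraic Processes*. Prentice-Hall.
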